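\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Small eigenvalues of hyperbolic surfaces\\ with a low density of cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every hyperbolic surface of finite area $V$ with $n\geq1$ cusps has at least $ne^{-1/\kappa}$ Laplacian eigenvalues below $\frac14-\kappa^2$, where $\kappa=\frac1{18}(n/V)^{1/3}$. This removes the hypothesis $g<an$ from a theorem of Hide and Thomas, and shows that a constant times $g/\log^3g$ cusps already force a non-zero small eigenvalue in genus $g$. We also determine how far below $\frac14$ the eigenvalues are forced. If $n=o(g)$ and $n\log^3g/g\to\infty$, the largest spectral gap in signature $(g,n)$ is $\frac14-\left(\frac94+o(1)\right)\left(n/4\pi^2g\right)^{2/3}$.
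\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

Throughout, $X$ is a connected oriented hyperbolic surface of genus $g$ with $n$ cusps, of area $\Vol(X)=2\pi(2g+n-2)$. An eigenvalue of its Laplacian is \emph{small} if it lies in $[0,\frac14)$. For $0\leq\kappa<\frac12$, let $N_X(\kappa)$ count the eigenvalues in $[0,\frac14-\kappa^2)$ with multiplicity. Otal and Rosas \cite{OR} proved that $N_X(0)\leq2g+n-2$. Hide and Thomas found a lower bound of the same order when the cusps are plentiful.

\begin{thm}[\cite{HT}]\label{thm:HT}
For each $a>0$ there is $b>0$ such that $N_X(0)\geq b(2g+n-2)$ whenever $g<an$.
\end{thm}

The constant $b$ is not explicit, and the theorem gives no information when $n=o(g)$. Our first result holds in every signature with a cusp.

\begin{thm}\label{thm:main}
Let $n\geq1$ and $\kappa=\frac1{18}\left(n/\Vol(X)\right)^{1/3}$. Then
\[
N_X(\kappa)\geq ne^{-1/\kappa}.
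\]
\end{thm}

In particular Theorem \ref{thm:HT} holds with $b=(2a+1)^{-1}\exp\left(-34(2a+1)^{1/3}\right)$. Every surface with $n\log^3n>18^3\Vol(X)$ has a non-zero small eigenvalue. If $g\to\infty$ and $n\log^3g/g\to\infty$, there are at least $g^{1-o(1)}$ of them.

The exponent $\frac13$ in the depth $\kappa$ is optimal, and for a low density of cusps we find the optimal constant. Put
\[
\kappa_*=\kappa_*(g,n)=\frac32\left(\frac{n}{2\pi^2(2g+n-2)}\right)^{1/3}.
\]

\begin{thm}\label{thm:sharp}
For each $\ep\in(0,1)$ there is $C>0$ such that the following hold whenever $1\leq n\leq g/C$.
\begin{enumerate}
\item Every $X$ of signature $(g,n)$ has $N_X\big((1-\ep)\kappa_*\big)\geq n\exp\left(-C(g/n)^{1/3}\right)$.
\item If $n\geq Cg/\log^3g$, then some $X$ of signature $(g,n)$ has $N_X\big((1+\ep)\kappa_*\big)=1$.
\end{enumerate}
\end{thm}

Let $\lambda_1(X)$ be the bottom of the non-zero spectrum. The two parts together give the following.

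\begin{cor}\label{cor:gap}
If $n/g\to0$ and $n\log^3g/g\to\infty$, then
\[
\frac14-\sup_{X\in\mathcal M_{g,n}}\lambda_1(X)\sim\frac94\left(\frac{n}{4\pi^2g}\right)^{2/3}.
\]
\end{cor}

We do not determine the optimal order of the \emph{number} of small eigenvalues when $n=o(g)$. Some loss compared with $n$ is expected: the principal congruence surfaces of prime level have $n\asymp g^{2/3}$, and Selberg's conjecture predicts that they have $N_X(0)=1$. Whether the factor $e^{-1/\kappa}$ can be replaced by a power of $\kappa$ remains open.

\subsection{Related work}

Zograf \cite{Zo} proved that $\lambda_1(X)=O((g+1)/n)$. This bound, like the conformal bounds for higher eigenvalues in \cite{Ha}, falls below $\frac14$ only when $n$ is a large multiple of $g$. Theorem \ref{thm:HT} is the closest earlier result. Its proof counts closed geodesics in pairs of pants and inserts them in Selberg's trace formula. We know of no earlier result producing a non-zero small eigenvalue on all surfaces of signature $(g,n)$ with $n=o(g)$. The range in Corollary \ref{cor:gap} is the one in which $\kappa_*^2$ dominates the error term in the bound $\lambda_1\leq\frac14+O(\log^{-2}g)$ for closed surfaces \cite{Ch}.

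In the other direction, Guo, Hua and Shen \cite{GHS} constructed surfaces with $n/g\to\theta$ and $\lambda_1\geq c(1+\theta)^{-2}$. By puncturing closed Weil--Petersson random surfaces they also obtained $\lambda_1\geq\frac14-\ep$ for $\theta$ small in terms of $\ep$. Our construction starts from the same closed surfaces. Random surfaces with cusps are far from extremal in our range. They have nearly optimal gaps for $n=o(\sqrt g)$ \cite{HHMTWZ,Hu}, but arbitrarily small gaps appear once $n$ grows faster than $\sqrt g$ \cite{SW}.

\subsection{A word on the proof}

Let $\rho=n/\Vol(X)$. We compress the wave operator at time $3T$ to one function in each cusp. By an area argument there are many geodesics running between cusps, and they force the resulting $n\times n$ matrix to have mean square eigenvalue at least of order $\rho T^3$. The spectrum above $\frac14$ contributes $O(1)$ to this, so small eigenvalues must appear when $T\asymp\rho^{-1/3}$. This use of positivity follows the Alon--Boppana theorem and Serre's counting version of it \cite{Ni,Se}. Theorem \ref{thm:main} needs only Lemmas \ref{lem:unfold}, \ref{lem:many} and \ref{lem:wave}.

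For Theorem \ref{thm:sharp} we fill in the cusps and regard them as attractive potentials at a periodic set of points of $\HH$. The Birman--Schwinger principle reduces part 1 to a lower bound for the norm of a matrix with non-negative entries. We bound it by counting tree-like closed walks. The resulting equation is the one for the edge of a compound free Poisson law \cite{NS}, although no free probability is used. For part 2 we choose the punctures one at a time, adapting the barrier method of Batson, Spielman and Srivastava \cite{BSS}.

\subsection{Notation}

The Laplacian $\Delta$ is non-negative, $\mu$ is hyperbolic area, and $B(a,R)$ is an open ball. A set is $R$-separated if its points are at mutual distance at least $R$. Given $\kappa$, we always write $\lambda=\frac14-\kappa^2$ and $s=\frac12+\kappa$. Implied constants are absolute unless we say otherwise.

\section{Geometric preliminaries}

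\subsection{Existence of many geodesics between cusps}

Write $X=\Gamma\backslash\HH$. For a cusp $\fa$ with stabiliser $\Gamma_\fa$, let $y_\fa$ be the height function on $\HH$ for which $y_\fa=1$ projects to a horocycle of length $1$. The regions $y_\fa>1$ embed disjointly in $X$. Let $\mathcal O_{\fa\fb}$ be the set of oriented complete geodesics from $\fa$ to $\fb$, and let $\ell=\ell(\gamma)\geq0$ be the length of $\gamma$ between the initial and final horocycles of length $1$. These geodesics correspond to the double cosets with lower left entry $c=e^{\ell/2}$ in \cite[Chapter 2]{Iw}. Summing over all ordered pairs of cusps, put
\[
\Sigma(T)=\sum_{\ell(\gamma)\leq T}e^{-\ell(\gamma)}.
\]
For a function $f$ on $\RR$, define the incomplete Eisenstein series
\[
E_\fa f(z)=\sum_{h\in\Gamma_\fa\backslash\Gamma}y_\fa(hz)^{1/2}f\big(-\log y_\fa(hz)\big).
\]

\begin{lem}\label{lem:unfold}
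For measurable $f_1,f_2\geq0$,
\[
\langle E_\fa f_1,E_\fb f_2\rangle=\delta_{\fa\fb}\int_\RR f_1f_2+\sum_{\gamma\in\mathcal O_{\fa\fb}}e^{-\ell/2}\int_\ell^\infty\frac{(f_1*f_2)(t)}{\sqrt{1-e^{\ell-t}}}\,dt.
\]
\end{lem}

\begin{proof}
Unfold $E_\fb f_2$. By the double coset decomposition, the constant term of $E_\fa f_1$ at $\fb$, at height $y=e^{-u}$, is
\[
\delta_{\fa\fb}\,y^{1/2}f_1(u)+\sum_\gamma\int_\RR e^{-v/2}f_1(v)\,dx,\qquad e^{-v}=\frac{y}{c^2(x^2+y^2)}.
\]
On each half-line $\pm x>0$ we have $|dx|=\frac1{2c}y^{1/2}e^{v/2}(1-e^{\ell-u-v})^{-1/2}dv$, with $v>\ell-u$. Integrate against $y^{1/2}f_2(u)\,y^{-2}dy$ and put $t=u+v$.
\end{proof}

\begin{lem}\label{lem:many}
With $\rho=n/\Vol(X)$, for all $T>0$,
\[
\Sigma(T)\geq\frac{n\rho}8\left(T-2\log\frac1\rho-2\right).
\]
\end{lem}

\begin{proof}
Let $v>0$, $f(u)=e^{u/2}\mathbf 1_{u\leq v/2}$ and $F=\sum_\fa E_\fa f$. Then $\int_XF=ne^{v/2}$ and $(f*f)(t)=e^{t/2}(v-t)_+$. After an integration by parts, a geodesic with $\ell\leq v$ contributes $\int_0^{v-\ell}2\sqrt{e^u-1}\,du\leq4e^{(v-\ell)/2}$ in Lemma \ref{lem:unfold}. With $P(v)=\sum_{\ell\leq v}e^{-\ell/2}$, Cauchy--Schwarz therefore gives
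\[
n\rho e^v\leq\int_XF^2\leq ne^{v/2}+4e^{v/2}P(v).
\]
Let $v_0=2\log(1/\rho)$, which is positive because $\rho\leq3/(2\pi)$. We may assume $T\geq v_0$, and then
\[
\Sigma(T)\geq\frac12\int_{v_0}^Te^{-v/2}P(v)\,dv\geq\frac n8\int_{v_0}^T(\rho-e^{-v/2})\,dv\geq\frac{n\rho}8(T-v_0-2).\qedhere
\]
\end{proof}

\subsection{Filling in and adding cusps}

Let $(r,\vartheta)$ be polar coordinates about $a\in\HH$ and put $\tau=\tau(r)=\log\coth(r/2)$. The complete hyperbolic metrics on $\HH$ and $\HH\setminus\{a\}$ are
\[
\frac{d\tau^2+d\vartheta^2}{\sinh^2\tau}\qquad\text{and}\qquad\frac{d\tau^2+d\vartheta^2}{\tau^2}.
\]
Write their ratio as $1+W_a$, where $W_a=\tau^{-2}\sinh^2\tau-1$. Then $W_a=O(e^{-2r})$ for $r\geq1$, and
\[
W_a\,d\mu=w(\tau)\,d\tau\,d\vartheta,\qquad0<w=\tau^{-2}-\sinh^{-2}\tau\leq\tfrac13,\qquad\int_0^\infty w\,d\tau=1.
\]
Put $W_a^R=W_a\mathbf 1_{B(a,R)}$ and $W_S^R=\sum_{a\in S}W_a^R$.

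Call a cusp \emph{$R$-isolated} if every geodesic leaving it has $\ell>2\log(2\pi/\tau_1)$, where $\tau_1=\tanh\tau(R)$. The next lemma is a form of the compactification argument of Brooks \cite{Br}.

\begin{lem}\label{lem:fill}
Let $g\geq2$. Fill in the $R$-isolated cusps of $X$, uniformise the result as $\Lambda\backslash\HH$, and let $S\subset\HH$ be the preimage of the added points. Then $S$ is $2R$-separated, and the area form of $X$ lifts to at least $(1+W_S^R)\,d\mu$.
\end{lem}

\begin{proof}
At each isolated cusp use the coordinates $(\tau,\vartheta)=(2\pi y,2\pi x)$. The closed regions $\tau\geq\tau_1$ embed disjointly in $X$. Let $t_1=\tau(R)$. Define a conformal metric on the filled surface as $\cosh^{-2}t_1$ times the metric of $X$ outside these regions, and as
\[
\frac{d\tau^2+d\vartheta^2}{\sinh^2(\tau-\tau_1+t_1)}
\]
inside them. Each filled region becomes a hyperbolic disc of radius $R$. Since $\tau_1=\tanh t_1$, the metric is $C^1$, and it has curvature at most $-1$ in the weak sense. By Ahlfors' lemma \cite{Ah} it is dominated by the hyperbolic metric of $\Lambda\backslash\HH$. Hence each lifted disc contains the ball of radius $R$ about its point of $S$, and these balls are disjoint.

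The metric of $X$ lifts to the complete hyperbolic metric of $\HH\setminus S$. By Schwarz's lemma it dominates those of $\HH$ and of $\HH\setminus\{a\}$ for every $a\in S$.
\end{proof}

\begin{lem}\label{lem:puncture}
Let $Y$ be a closed hyperbolic surface, and let $X$ be the complement of a finite set whose preimage $S\subset\HH$ is $2R$-separated, with $R\geq1$. The complete hyperbolic metric of $X$ is $e^{2\phi}$ times that of $Y$, where
\[
1\leq e^{2\phi}\leq\big(1+O(e^{-2R})\big)(1+W_S^R).
\]
\end{lem}

\begin{proof}
The lower bound is Schwarz's lemma. Let $\phi_a=\frac12\log(1+W_a)$ and $\Phi=\sum_{a\in S}\phi_a$. If $d=d(z,a)\geq R$, then $B(a,R)$ contains a unit ball centred at distance $d-R+1$ from $z$. So $O(e^{d-R})$ points of $S$ have distance in $[R,d]$ from $z$. It follows that the points with $d(z,a)\geq R$ contribute $O(e^{-2R})$ to $\Phi(z)$. There is at most one other point, so it suffices to show that $\phi\leq\Phi$.

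The curvature equations give $-\Delta\phi=e^{2\phi}-1$ and
\[
-\Delta\Phi=\sum_a(e^{2\phi_a}-1)\leq e^{2\Phi}-1.
\]
Thus $\phi-\Phi$ is strictly subharmonic where it is positive. It is also bounded near the punctures. So $(\phi-\Phi)_+$ extends to a subharmonic function on $Y$. This function is constant, and the constant must be zero.
\end{proof}

\section{Analytic preliminaries}

\subsection{The wave operator in the cusps}

\begin{lem}\label{lem:wave}
For $T>0$ and $0\leq\kappa<\frac12$,
\[
T^2\,\Sigma(T)\leq4n\cosh^2(3\kappa T)+4N_X(\kappa)\cosh^2(3T/2).
\]
\end{lem}

\begin{proof}
For $f\in C_c^\infty(\RR)$ we have $(\Delta-\frac14)E_\fa f=-E_\fa f''$. As in \cite{LP}, uniqueness for the wave equation gives
\[
2\cos\Big(t\sqrt{\Delta-\tfrac14}\Big)E_\fa f=E_\fa\big(f(\cdot-t)+f(\cdot+t)\big),
\]
and this extends by continuity to compactly supported $f\in L^2(\RR)$. Take $f=T^{-1/2}\mathbf 1_{[-T,0]}$. The functions $E_\fa f$ are supported in the regions $y_\fa\geq1$ and are orthonormal. Let $A$ be the compression of the operator above, with $t=3T$, to their span.

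The function $f(\cdot-3T)*f$ is supported in $[T,3T]$ and has integral $T$. By Lemma \ref{lem:unfold},
\[
A_{\fa\fb}\geq T\sum_{\gamma\in\mathcal O_{\fa\fb},\ \ell\leq T}e^{-\ell/2},\qquad\text{so}\qquad\Tr A^2\geq T^2\,\Sigma(T).
\]
On the other hand, the eigenvalues of $A$ lie in $[-2,2\cosh(3T/2)]$. By the min-max principle, at most $N_X(\kappa)$ of them exceed $2\cosh(3\kappa T)$.
\end{proof}

\subsection{Punctures as potentials}

In the rest of this section $\kappa\to0^+$, and $o(1)$ is uniform in all other data. On $H^1(\HH)$ put $Q(f)=\int(|\nabla f|^2-\lambda f^2)\,d\mu$. Let $G$ denote $(\Delta_\HH-\lambda)^{-1}$ and also its kernel. Let $\varphi(r)$ be the radial solution of $\Delta\varphi=\lambda\varphi$ with $\varphi(0)=1$.

We use the following standard facts (see \cite[Chapter 1]{Iw}). The hypergeometric series for $G$ gives
\begin{equation}\label{eq:Gk}
G(r)\geq\frac{\Gamma(s)^2}{4\pi\Gamma(2s)}\,k(r)=\big(\tfrac14+o(1)\big)k(r),\qquad k(r):=\cosh^{-2s}(r/2).
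\end{equation}
We have $0<\varphi(r)=O\big((1+r)e^{-(1/2-\kappa)r}\big)$. For fixed $\kappa$, as $\tau\to0$,
\begin{equation}\label{eq:phi}
\varphi=c(\kappa)\left(\frac\tau2\right)^{\frac12-\kappa}+c(-\kappa)\left(\frac\tau2\right)^{\frac12+\kappa}+O_\kappa(\tau^2),\qquad c(\kappa)=\frac{\Gamma(\kappa)}{\sqrt\pi\,\Gamma(\frac12+\kappa)},
\end{equation}
and this expansion may be differentiated. Finally, the mean of a solution of $\Delta u=\lambda u$ over a circle of radius $r$ is $\varphi(r)$ times its value at the centre.

\begin{lem}\label{lem:single}
Let $\psi=\tau^{1/2-\kappa}$, $\nu=\lambda W_a\psi$ and $p=\int\nu\varphi\,d\mu$, all centred at $a$. Then $G\nu=\psi-q\varphi$ for a constant $q$, and
\[
p\to2\sqrt2,\qquad q\sim\sqrt2\,\pi\kappa,\qquad2\pi\lambda\int_0^\infty w\,\tau^{1/2}\varphi\,d\tau\to2\sqrt2.
\]
\end{lem}

\begin{proof}
In the variable $\tau$ we have $\psi''=-\lambda\tau^{-2}\psi$ and $\varphi''=-\lambda\varphi/\sinh^2\tau$. Hence $(\Delta-\lambda)\psi=\nu$ away from $a$, and by (\ref{eq:phi})
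\[
p=2\pi\big[\psi\varphi'-\psi'\varphi\big]_0^\infty=-4\pi\kappa\,c(-\kappa)\,2^{-\frac12-\kappa}\to2\sqrt2.
\]
By dominated convergence, the last integral in the statement has the same limit. The mean value property gives
\[
G\nu(r)=G(r)\int_{B(a,r)}\nu\varphi\,d\mu+\varphi(r)\int_{\HH\setminus B(a,r)}\nu G\,d\mu.
\]
This is $o(|\log r|)$ as $r\to0$ and $o(\varphi(r))$ as $r\to\infty$. So the radial solution $\psi-G\nu$ is regular at $a$ and equals $q\varphi$, with $q=\lim_{r\to\infty}\psi/\varphi=2^{1/2-\kappa}/c(\kappa)$.
\end{proof}

\begin{lem}\label{lem:BS}
Let $S\subset\HH$ be $2R$-separated, with $e^{-R}\leq\kappa^{2/3}$. Suppose that
\begin{equation}\label{eq:pos}
\int|\nabla f|^2\,d\mu\geq\lambda\int(1+W_S^R)f^2\,d\mu\qquad\text{for all }f\in C_c^\infty(\HH).
\end{equation}
Then the matrix with entries $k(a,b)=k(d(a,b))$ for $a\neq b$, and zero diagonal, has norm at most $(2\pi+o(1))\kappa$ on $\ell^2(S)$.
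\end{lem}

\begin{proof}
Split $\nu=\nu_0+\nu_1$ into its parts inside and outside $B(a,R)$. We have
\[
\int\nu_1(\psi+\varphi)\,d\mu=O\Big(\int_0^{3\kappa^{2/3}}\tau^{1-2\kappa}\log\frac1\tau\,d\tau\Big)=o(\kappa).
\]
Thus $p_0=\int\nu_0\varphi\,d\mu\to2\sqrt2$. Since $G\nu_0\leq G\nu\leq\psi$,
\begin{equation}\label{eq:diag}
\langle\nu_0,\psi\rangle-\langle\nu_0,G\nu_0\rangle=qp_0+\langle G\nu_0,\nu_1\rangle\leq qp_0+o(\kappa).
\end{equation}

Let $c_a\geq0$ be finitely supported, and put $\xi=\sum c_a\nu_{0,a}$, where $\nu_{0,a}$ is centred at $a$. By Cauchy--Schwarz and (\ref{eq:pos}),
\[
\langle\xi,|f|\rangle^2\leq\langle\nu_0,\psi\rangle\Big(\sum c_a^2\Big)Q(f).
\]
By duality, applied to bounded truncations of $\xi$, we get $\langle\xi,G\xi\rangle\leq\langle\nu_0,\psi\rangle\sum c_a^2$. The balls are disjoint, so the mean value property gives $\langle\nu_{0,a},G\nu_{0,b}\rangle=p_0^2\,G(a,b)$ for $a\neq b$. With (\ref{eq:diag}) this yields
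\[
\sum_{a\neq b}c_ac_b\,G(a,b)\leq\Big(\frac q{p_0}+o(\kappa)\Big)\sum c_a^2=\Big(\frac\pi2+o(1)\Big)\kappa\sum c_a^2.
\]
The entries are non-negative, so the lemma follows from (\ref{eq:Gk}).
\end{proof}

\subsection{The critical density}

\begin{prop}\label{prop:density}
Let $S$ be as in Lemma \ref{lem:BS} and invariant under a torsion-free lattice $\Lambda$. Then its density $\rho=|\Lambda\backslash S|/\Vol(\Lambda\backslash\HH)$ satisfies
\[
\rho\leq\Big(\frac{8\pi}{27}+o(1)\Big)\kappa^3.
\]
\end{prop}

\begin{proof}
We may assume $S\neq\emptyset$. Fix $\ep\in(0,1)$ and an integer $J\geq2$. In this proof, constants may depend on both. Let $z=2\pi(1+\ep)\kappa$, and let $A$ be $z^{-1}$ times the matrix of Lemma \ref{lem:BS}. For small $\kappa$ we have $\|A\|\leq1-\ep/3$. Hence $M=(1-A)^{-1}$ has non-negative entries and $\frac12\leq M\leq3/\ep$ as an operator. Put $m_a=M_{aa}\geq1$, and let $\bar m$ be the mean of $m_a$ over $\Lambda\backslash S$.

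\medskip\noindent\textbf{Step 1: closed walks.}
For finite $F\subset S$, let $M^F$ be the inverse of $1-A$ restricted to $S\setminus F$. Remove the last step of a closed walk at $a_1$, and decompose the rest at the last visit to $a_1$, then at the last visit to the next vertex, and so on. This gives
\begin{equation}\label{eq:loop}
m_{a_1}=1+\sum_{j\geq2}\ \sum_{a_2,\dots,a_j}\ \prod_{i=1}^jM^{\{a_1,\dots,a_{i-1}\}}_{a_ia_i}A_{a_ia_{i+1}},
\end{equation}
where $a_1,\dots,a_j$ are distinct and $a_{j+1}=a_1$.

Call $a,b$ \emph{close} if $M_{ab}\geq\kappa$. Every point is close to itself, and to $O(\kappa^{-2})$ points in all, since $\sum_bM_{ab}^2\leq\|M\|^2$. The Schur complement formula gives
\[
M^F_{bb}=m_b-M_{bF}(M_{FF})^{-1}M_{Fb}\geq m_b-2\sum_{a\in F}M_{ab}^2.
\]
So a tuple of length $j\leq J$ with no close pair contributes at least $(1-o(1))\prod m_{a_i}A_{a_ia_{i+1}}$ to (\ref{eq:loop}).

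\medskip\noindent\textbf{Step 2: smoothing the points.}
Let $r_0=\kappa^{-1/2}$, and let $u_a$ be the uniform probability density on $B(a,r_0)$. For an arbitrary tuple put
\[
\Omega(a_1,\dots,a_j)=z^{-j}\int_{\HH^j}\prod_{i=1}^jm_{a_i}u_{a_i}(x_i)\,k(x_i,x_{i+1}),\qquad x_{j+1}=x_1.
\]
Let $k_0=1/\cosh(d/2)$. In the disc model centred at $y$, the function $k_0(y,\cdot)^2$ is $1-|\zeta|^2$, which is superharmonic. By Cauchy--Schwarz, for all $y,y'$,
\[
\int u_a(x)\,k_0(y,x)k_0(x,y')\,d\mu(x)\leq k_0(y,a)k_0(a,y').
\]
The remaining factor $k/k_0=k_0^{2\kappa}$ changes by a factor at most $e^{2\kappa r_0}=1+o(1)$ when both arguments move by at most $r_0$. Integrating one variable at a time, we obtain for distinct points
\begin{equation}\label{eq:smooth}
\Omega(a_1,\dots,a_j)\leq(1+o(1))\prod m_{a_i}A_{a_ia_{i+1}}.
\end{equation}

Let $U=\sum_am_au_a$. This function is $\Lambda$-invariant with mean $\rho\bar m$, and it is $O(1)$ because $S$ is separated. Let $K$ be the operator with kernel $k$. A beta integral gives its Selberg transform,
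\[
\hat k(t)=4\pi\,|\Gamma(\kappa+it)|^2/\Gamma(s)^2.
\]
So $K\geq0$ and $\|K\|=O(\kappa^{-2})$. Also $\|k\|_{L^2(\HH)}^2=2\pi/\kappa$.

We claim that the tuples with a close pair contribute $o(1)$ to the mean over $a_1\in\Lambda\backslash S$ of $\sum_{a_2,\dots,a_j}\Omega$. By cyclic symmetry we may suppose that $a_1$ is close to $a_l$, where $l\geq2$. Summing over the other points leaves
\[
z^{-j}m_{a_1}m_{a_l}\iint u_{a_1}(x)u_{a_l}(y)\,\Theta_{l-2}(x,y)\,\Theta_{j-l}(x,y),
\]
where $\Theta_i$ is the symmetric kernel of $K(UK)^i$. Now $\|\Theta_i(x,\cdot)\|_2=O(\kappa^{-2i-1/2})$ and $u_{a_l}=O(e^{-r_0})$. As there are $O(\kappa^{-2})$ choices of $a_l$, the total is $O(\kappa^{-3j}e^{-r_0})=o(1)$.

Let $\tr$ be the trace per unit area on $\Lambda$-invariant operators on $L^2(\HH)$, that is, the mean of the diagonal of the kernel over $\Lambda\backslash\HH$. The mean of $\sum\Omega$ over all tuples of length $j$ equals $\rho^{-1}z^{-j}\tr\big((UK)^j\big)$. Thus (\ref{eq:loop}) and (\ref{eq:smooth}) give
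\begin{equation}\label{eq:mbar}
\bar m\geq(1-o(1))\Big(1+\frac1\rho\sum_{j=2}^Jz^{-j}\tr\big((UK)^j\big)\Big).
\end{equation}

\medskip\noindent\textbf{Step 3: the fixed point inequality.}
The kernel of $K^j$ is constant on the diagonal. H\"older's inequality for the semifinite trace $\tr$ \cite{FK} therefore gives
\[
\rho\bar m\,\tr K^j=\tr\big(K^{1/2}UK^{1/2}\cdot K^{j-1}\big)\leq\big(\tr(UK)^j\big)^{1/j}\big(\tr K^j\big)^{1-1/j}.
\]
Hence $\tr\big((UK)^j\big)\geq(\rho\bar m)^j\tr K^j$. By Plancherel's formula and Fatou's lemma,
\[
\tr K^j=\frac1{2\pi}\int_0^\infty\hat k(t)^j\,t\tanh(\pi t)\,dt\geq(1-o(1))\frac{4^j\kappa^{3-2j}}2I_j,
\]
where $I_j=\int_0^\infty t^2(1+t^2)^{-j}dt$. Put $\alpha=4\rho/(z\kappa^2)$ and $x=\alpha\bar m$. Then (\ref{eq:mbar}) implies
\[
x\geq(1-o(1))\Big(\alpha+\frac1{\pi(1+\ep)}\sum_{j=2}^JI_jx^j\Big).
\]
The term $j=2$ shows that $x$, and hence $\alpha$, stays bounded. Pass to any limit point of $(\alpha,x)$ as $\kappa\to0$, and then let $J\to\infty$. The series $\sum_{j\geq2}I_jx^j$ diverges for $x>1$ and equals $\frac\pi2x(1-\sqrt{1-x})$ for $0\leq x\leq1$. So the limit point has $x\leq1$ and
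\[
\alpha\leq\frac x2\big(1+\sqrt{1-x}\big)+\ep\leq\frac{16}{27}+\ep,
\]
the maximum being at $x=\frac89$. Since $\rho=\frac\pi2(1+\ep)\alpha\kappa^3$ and $\ep$ is arbitrary, the proposition follows.
\end{proof}

\section{Eigenvalue comparison}

\subsection{From the surface to the plane}

\begin{prop}\label{prop:local}
There is an absolute constant $C_0$ with the following property. Let $X,\Lambda,S$ be as in Lemma \ref{lem:fill} with $R\geq1$, let $0<\kappa<\frac12$, and let $L\geq\max(R,3)$. One can delete $O(N_X(\kappa)e^{4L})$ orbits from $S$ so that the remaining set $S'$ satisfies
\[
\int|\nabla f|^2\,d\mu\geq\big(\lambda-C_0L^{-2}\big)\int(1+W_{S'}^R)f^2\,d\mu\qquad\text{for all }f\in C_c^\infty(\HH).
\]
\end{prop}

\begin{proof}
Call $x\in\Lambda\backslash\HH$ \emph{bad} if (\ref{eq:pos}) fails for some $f$ supported in $B(\tilde x,L)$, where $\tilde x$ is a lift of $x$. Points have zero capacity and $W_a$ is integrable, so we can take $f$ to vanish near $S$. Then $F=(\sum_{h\in\Lambda}f^2\circ h)^{1/2}$ is a compactly supported Lipschitz function on $X$, and $|\nabla F|^2\leq\sum_h|\nabla f|^2\circ h$. By conformal invariance of the Dirichlet integral and Lemma \ref{lem:fill}, its Rayleigh quotient on $X$ is less than $\lambda$. Its support lies in $B(x,L)$. By the min-max principle, a $2L$-separated set of bad points therefore has at most $N_X(\kappa)$ elements.

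Choose a maximal such set and delete all orbits within distance $4L$ of it. This deletes $O(N_X(\kappa)e^{4L})$ orbits. If $x$ is bad, then $W_{S'}^R$ vanishes on $B(\tilde x,L)$. Since $\lambda<\frac14$ and $W_{S'}^R\leq W_S^R$, inequality (\ref{eq:pos}) now holds for $S'$ whenever $f$ is supported in any ball of radius $L$.

We finish by IMS localisation. Fix $\eta\in C_c^\infty(1,2)$ with $\int\eta^2=1$, and put $l=L/3$. For $(u,v)\in\RR^2$ define on the upper half-plane
\[
\chi_{u,v}(x+iy)=l^{-1/2}\,\eta\Big(\frac{v-\log y}l\Big)\,\eta\big(xe^{-v}-u\big).
\]
Its support lies within distance $2l+1\leq L$ of $e^v(u+1+i)$. At every point, $\iint\chi_{u,v}^2\,du\,dv=1$ and
\[
\iint|\nabla\chi_{u,v}|^2\,du\,dv\leq\|\eta'\|_2^2\,(l^{-2}+e^{-2l})\leq C_0L^{-2}.
\]
Hence $\iint|\nabla(\chi_{u,v}f)|^2\,du\,dv\leq|\nabla f|^2+C_0L^{-2}f^2$. Apply (\ref{eq:pos}) for $S'$ to each $\chi_{u,v}f$ and integrate over $(u,v)$.
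\end{proof}

\subsection{Choosing punctures on a closed surface}

We start from the following surfaces.

\begin{thm}[\cite{HMT,Mi,Mo}]\label{thm:closed}
There is $c>0$ such that for all large $g$ some closed hyperbolic surface $Y$ of genus $g$ has the following properties.
\begin{enumerate}
\item $\lambda_1(Y)\geq\frac14-O(g^{-c})$.
\item The injectivity radius of $Y$ is at least $g^{-1/24}$.
\item The set $Y_0$ of points with injectivity radius at least $\frac16\log g$ has area $(1-O(g^{-1/3}))\Vol(Y)$.
\end{enumerate}
\end{thm}

Indeed, a Weil--Petersson random surface has each property with probability tending to $1$. The first is the main theorem of \cite{HMT}, and the other two are in \cite[Section 1]{Mo}, building on \cite{Mi}.

In this subsection we work along a sequence with $g\to\infty$, $\kappa\to0$ and $\kappa\log g\to\infty$. We put
\[
V=\Vol(Y),\qquad R=\tfrac54\log(1/\kappa),\qquad\omega=\kappa/3.
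\]
Let $u_0,u_1,\dots$ be an orthonormal basis of real eigenfunctions of $Y$, with eigenvalues $\frac14+t_j^2$ in increasing order. For large $g$ and $j\geq1$, each $t_j$ lies in $\mathcal D=\RR\cup i[-\kappa/6,\kappa/6]$. For $a\in Y_0$ we identify $B(a,R)$ with a ball in $\HH$.

\begin{lem}\label{lem:resolvent}
There is $\kappa_1\geq\kappa$ with $\kappa_1\sim\kappa$ such that, for large $g$, all $a\in Y_0$ and all $\xi\in L^2(B(a,R))$,
\begin{equation}\label{eq:res}
\sum_{j\geq1}\frac{\langle\xi,u_j\rangle^2}{t_j^2+\kappa_1^2}\leq\langle\xi,G\xi\rangle,
\end{equation}
and
\begin{equation}\label{eq:trace}
\sum_{j\geq1}\Big(\frac1{t_j^2+\omega^2}-\frac1{t_j^2+\kappa_1^2}\Big)\leq\Big(\frac\pi6+o(1)\Big)\kappa V.
\end{equation}
\end{lem}

\begin{proof}
Let $L=\frac17\log g$. Fix a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. For $\beta\in[\omega,2\kappa]$ put
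\[
h_\beta(t)=\frac1\beta\int_0^\infty e^{-\beta u}\chi(u/L)\cos(tu)\,du.
\]
Without the cutoff this is $(t^2+\beta^2)^{-1}$. Since $\kappa L\to\infty$, four integrations by parts in the error term give
\begin{equation}\label{eq:approx}
h_\beta(t)=\frac1{t^2+\beta^2}+o\Big(\frac{\kappa^2}{(|t|+\kappa)^4}\Big)\qquad\text{uniformly on }\mathcal D.
\end{equation}
Choose $\kappa_1/\kappa\to1$ slowly enough, and $\beta=(\kappa+\kappa_1)/2$. Then $(t^2+\kappa_1^2)^{-1}\leq h_\beta(t)\leq(t^2+\kappa^2)^{-1}$ on $\mathcal D$, and $h_\beta(i/2)\geq0$. By finite propagation speed, the quadratic form of $h_\beta(\sqrt{\Delta-1/4})$ at $\xi$ is the same on $Y$ and on $\HH$, because $L+2R\leq\frac16\log g$. This proves (\ref{eq:res}).

Let $F(t_j)$ be the summand in (\ref{eq:trace}). On $\mathcal D$ we have $F(t)\asymp\kappa^2(|t|+\kappa)^{-4}$. By (\ref{eq:approx}), the function $h=h_\omega-h_{\kappa_1}$ equals $(1+o(1))F$ on $\mathcal D$. Also $h(i/2)\geq0$. For $x\in Y_0$ only the identity contributes to the pre-trace formula for $h$, so
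\[
\sum_{j\geq1}F(t_j)u_j(x)^2\leq\frac{1+o(1)}{2\pi}\int_0^\infty F(t)\,\pi t^2\,dt=(1+o(1))\frac\pi4(\kappa_1-\omega).
\]
For $x\notin Y_0$ we use $F(t_j)=O\big(\kappa^{-2}(\frac54+t_j^2)^{-2}\big)$. On an embedded ball of radius $g^{-1/24}$, the local elliptic estimate gives $f(x)^2=O\big(g^{1/12}\|(1+\Delta)f\|_2^2\big)$. The sum at $x$ is therefore $O(\kappa^{-2}g^{1/12})$, and these points contribute $O(\kappa^{-2}g^{-1/4}V)=o(\kappa V)$. Integrating over $Y$ gives (\ref{eq:trace}).
\end{proof}

Let $\cH$ be the span of $u_1,\dots,u_m$. All estimates below are uniform in $m$. On $\cH$ put $P=\Delta-\frac14+\kappa_1^2$. For $a\in Y_0$, let $\cV_a\geq0$ be the operator on $\cH$ with quadratic form $\lambda\int W_a^Rf^2\,d\mu$.

\begin{lem}\label{lem:average}
For $a\in Y_0$ the operator $P-\cV_a$ is positive definite. The operators $\cT_a=\cV_a+\cV_a(P-\cV_a)^{-1}\cV_a$ satisfy
\[
\int_{Y_0}\cT_a\,d\mu(a)\leq\frac{2+o(1)}{\pi\kappa}.
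\]
\end{lem}

\begin{proof}
Let $v\in\cH$. By (\ref{eq:res}), $\langle\xi,v\rangle^2\leq Q(G\xi)\langle Pv,v\rangle$ for all $\xi\in L^2(B(a,R))$. The Riesz representation theorem in $(H^1(\HH),Q)$ then provides $\tilde v$ with $\tilde v=v$ on $B(a,R)$ and $Q(\tilde v)\leq\langle Pv,v\rangle$. Hardy's inequality in $\tau$ gives $Q(\tilde v)\geq\frac14\int W_a\tilde v^2\,d\mu$. So $\cV_a\leq4\lambda P$, which proves the first claim.

Write $\tilde v=v_0(\tau)+v_\perp$, where $v_0$ is the mean over $\vartheta$. By the inequalities of Hardy and Wirtinger,
\begin{align*}
\langle(P-\cV_a)v,v\rangle&\geq\iint\big(\tilde v_\tau^2+\tilde v_\vartheta^2-\lambda\tau^{-2}\tilde v^2\big)\,d\tau\,d\vartheta\\
&\geq2\pi\int\big(v_0'^2-\lambda\tau^{-2}v_0^2\big)\,d\tau+\iint v_\perp^2\,d\tau\,d\vartheta.
\end{align*}
For $f\in\cH$ we have
\[
\langle\cT_af,f\rangle=\langle\cV_af,f\rangle+\sup_{v\in\cH}\big(2\langle\cV_af,v\rangle-\langle(P-\cV_a)v,v\rangle\big).
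\]
We maximise over $v_\perp$ and $v_0$ separately. The first gives at most $\langle\cV_af,f\rangle$, since $\lambda w\leq1$. For the second, the Green function of $-\partial_\tau^2-\lambda\tau^{-2}$ on $(0,\infty)$ is
\[
\frac1{2\kappa}\min(\tau,\tau')^{\frac12+\kappa}\max(\tau,\tau')^{\frac12-\kappa}\leq\frac{\sqrt{\tau\tau'}}{2\kappa}.
\]
Let $f_0(a,\tau)$ be the mean of the lift of $f$ over the circle about $a$ with coordinate $\tau$. We obtain
\[
\langle\cT_af,f\rangle\leq2\langle\cV_af,f\rangle+\frac{\pi\lambda^2}\kappa\Big(\int_0^\infty w\,\tau^{1/2}|f_0(a,\tau)|\,d\tau\Big)^2.
\]

Now integrate over $a$. The first term gives $O(\|f\|_2^2)$. The circular mean multiplies $u_j$ by its spherical function, which for $j\geq1$ is bounded in modulus by $\varphi$. So $\|f_0(\cdot,\tau)\|_{L^2(Y)}\leq\varphi\,\|f\|_2$. By Minkowski's inequality and Lemma \ref{lem:single}, the second term gives at most
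\[
\frac\pi\kappa\Big(\frac{2\sqrt2+o(1)}{2\pi}\Big)^2\|f\|_2^2=\frac{2+o(1)}{\pi\kappa}\|f\|_2^2.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:barrier}
Fix $\theta<8\pi/27$ and let $1\leq n\leq\theta\kappa^3V$. For large $g$ there are $2R$-separated points $a_1,\dots,a_n\in Y_0$ such that every $f\in H^1(Y)$ with mean zero satisfies
\begin{equation}\label{eq:goal}
\int_Y|\nabla f|^2\,d\mu\geq\big(\tfrac14-\kappa_1^2\big)\int_Y\Big(1+\sum_iW_{a_i}^R\Big)f^2\,d\mu.
\end{equation}
\end{prop}

\begin{proof}
We first work on $\cH$. Let $\delta=(\kappa_1^2-\omega^2)/n$, and put
\[
P_0=\Delta-\tfrac14+\omega^2,\qquad P_i=P_{i-1}+\delta-\cV_{a_i}.
\]
We choose the points inductively so that $P_i$ is positive definite and $\Tr P_i^{-1}\leq\Tr P_{i-1}^{-1}$.

Suppose $a_1,\dots,a_{i-1}$ have been chosen, with $i\leq n$. Let $Z=(P_{i-1}+\delta)^{-1}$ and $D=Z-P^{-1}$. Since $P_{i-1}+\delta\leq P$, we have $D\geq0$. By induction and (\ref{eq:trace}),
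\[
\Tr D\leq\Tr P_0^{-1}-\Tr P^{-1}\leq\big(\tfrac\pi6+o(1)\big)\kappa V.
\]
The points of $Y_0$ at distance at least $2R$ from the earlier ones have area $(1-o(1))V$, because $ne^{2R}=O(\kappa^{1/2}V)$. By Lemma \ref{lem:average}, the mean over these points of
\begin{equation}\label{eq:cost}
\Tr(\cT_aD)+\frac{\Tr(\cT_aZ^2)}{\delta\Tr Z^2}
\end{equation}
is at most
\[
\frac{2+o(1)}{\pi\kappa V}\Big(\frac\pi6\kappa V+\frac{9n}{8\kappa^2}\Big)\leq\frac13+\frac{9\theta}{4\pi}+o(1)<1.
\]
Choose $a_i$ among them so that (\ref{eq:cost}) is less than $1$.

Write $\cV=\cV_{a_i}$, $\cT=\cT_{a_i}$ and $B=1-\cV^{1/2}P^{-1}\cV^{1/2}$. Then $B$ is positive definite and $\cT=\cV^{1/2}B^{-1}\cV^{1/2}$. The non-negative matrix $B^{-1/2}\cV^{1/2}D\cV^{1/2}B^{-1/2}$ is bounded by its trace, which is $\Tr(\cT D)$. Hence
\[
1-\cV^{1/2}Z\cV^{1/2}\geq\big(1-\Tr(\cT D)\big)B.
\]
So $P_i=Z^{-1}-\cV$ is positive definite, and Woodbury's identity gives
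\[
\Tr P_i^{-1}\leq\Tr Z+\frac{\Tr(\cT Z^2)}{1-\Tr(\cT D)}\leq\Tr Z+\delta\Tr Z^2\leq\Tr P_{i-1}^{-1}.
\]
This completes the induction. Since $P_n=P-\sum\cV_{a_i}$ and $\lambda\geq\frac14-\kappa_1^2$, inequality (\ref{eq:goal}) holds on $\cH$.

Let $m\to\infty$, and pass to a subsequence along which the points converge in the compact set $Y_0$. The limit points are $2R$-separated, and (\ref{eq:goal}) holds for every finite combination of the $u_j$ with $j\geq1$. Density and Fatou's lemma extend it to all $f\in H^1(Y)$ with mean zero.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:sharp}}

As before, $\rho=n/\Vol(X)$. Note that $\rho=\frac{8\pi}{27}\kappa_*^3$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $x=\rho^{-1/3}>1$ and $T=6x$, so that $\kappa=1/(3T)$. We have $2\log(1/\rho)+2=6\log x+2\leq3.1x$. Lemma \ref{lem:many} therefore gives
\[
T^2\,\Sigma(T)\geq\tfrac18\cdot36\cdot2.9\,n>13n.
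\]
Since $4\cosh^2(1)<10$ and $4\cosh^2(3T/2)\leq2e^{3T}$, Lemma \ref{lem:wave} gives
\[
13n\leq10n+2N_X(\kappa)e^{1/\kappa}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}, part 1]
Suppose the statement fails for some $\ep$, and put $\kappa=(1-\ep)\kappa_*$. Then there is a sequence of surfaces with $n/g\to0$ such that $N_X(\kappa)=o(ne^{-B/\kappa})$ for every fixed $B$. Let $R=\frac23\log(1/\kappa)$.

Lemma \ref{lem:wave} with $T=1/\kappa$ gives $\Sigma(1/\kappa)=O(\kappa^2n)$. Each cusp that is not $R$-isolated contributes at least a constant times $\kappa^{4/3}$ to this sum. So all but $O(\kappa^{2/3}n)$ cusps are $R$-isolated. Fill them in as in Lemma \ref{lem:fill}. By Gauss--Bonnet, $\Vol(\Lambda\backslash\HH)\leq\Vol(X)$.

Fix $B$ so large that $1+C_0B^{-2}\leq(1+\ep)^2$, and apply Proposition \ref{prop:local} with $L=B/\kappa$. Only $o(n)$ orbits are deleted, so $S'$ has density at least $(1-o(1))\rho$. It satisfies the hypotheses of Lemma \ref{lem:BS} with $\kappa$ replaced by $(1+\ep)\kappa=(1-\ep^2)\kappa_*$. Proposition \ref{prop:density} now gives
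\[
(1-o(1))\rho\leq\Big(\frac{8\pi}{27}+o(1)\Big)(1-\ep^2)^3\kappa_*^3=(1+o(1))(1-\ep^2)^3\rho,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}, part 2]
It suffices to construct $X$ eventually along any sequence of signatures with $n/g\to0$ and $n\log^3g/g\to\infty$. Put $\kappa=(1+\frac\ep2)\kappa_*$, so that $\kappa\to0$ and $\kappa\log g\to\infty$. Take $Y$ from Theorem \ref{thm:closed}. Then
\[
\frac{n}{\kappa^3\Vol(Y)}\to\frac{8\pi}{27}\Big(1+\frac\ep2\Big)^{-3},
\]
so Proposition \ref{prop:barrier} applies. Let $X=Y\setminus\{a_1,\dots,a_n\}$ with its complete hyperbolic metric. The points lie in $Y_0$, so their preimage in $\HH$ is $2R$-separated.

We have $e^{-2R}=\kappa^{5/2}$, and the Dirichlet integral is conformally invariant. So (\ref{eq:goal}) and Lemma \ref{lem:puncture} give
\[
\int_X|\nabla f|^2\,d\mu_X\geq\big(1-O(\kappa^{5/2})\big)\big(\tfrac14-\kappa_1^2\big)\int_Xf^2\,d\mu_X
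\]
for all $f\in H^1(X)\subset H^1(Y)$ with $\int_Yf\,d\mu_Y=0$. This is a single linear condition. The constant on the right is $\frac14-(1+o(1))\kappa^2$, which eventually exceeds $\frac14-(1+\ep)^2\kappa_*^2$. By the min-max principle, zero is the only eigenvalue of $X$ below this value.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gap}]
In this range $(g/n)^{1/3}=o(\log n)$, so the lower bound in part 1 of Theorem \ref{thm:sharp} eventually exceeds $1$. The two parts give $\frac14-\sup\lambda_1\sim\kappa_*^2$, and $\kappa_*^2\sim\frac94(n/4\pi^2g)^{2/3}$.
\end{proof}

\end{document}
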